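\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue,urlcolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ddbar}{\partial\bar{\partial}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Pluricanonical forms are Poincar\'e series]{Pluricanonical Forms of Weight at Least Two on Manifolds of General Type Are Poincar\'e Series}
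\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a projective manifold of general type and $M\to X$ a Galois covering. We prove that for every $m\ge2$, each $m$-canonical form on $X$ is the Poincar\'e series of an integrable holomorphic form on $M$. The bound on $m$ is sharp. For general coverings in higher dimensions, earlier results required $K_X$ to be ample and $m$ to be sufficiently large. The proof turns the $L^2$-estimate for $\dbar$ into an $\ell^1$-estimate by convolving the dual metric over the deck group. As an application, we extend McMullen's amenability criterion for the norm of the Poincar\'e map to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Summing the translates of an integrable holomorphic form is the oldest way to construct automorphic forms. The completeness problem asks whether every automorphic form arises in this way. In one variable it was solved by Poincar\'e, and its solution is a basic tool in Teichm\"uller theory. In several variables the $L^2$ theory of coverings is well developed (see \cite{Kol95, CD01}), but a Poincar\'e series needs an $L^1$ section. When the group grows exponentially, this is a much stronger requirement.

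Throughout the paper, $(M,\omega)$ is a connected K\"ahler manifold of dimension $n$, with volume form $dV$. We fix a group $\Gamma$ of holomorphic isometries of $M$ which acts properly discontinuously with compact quotient. The action need not be free. The main examples are Galois coverings of projective manifolds, always understood to be unramified, and bounded domains with a compact quotient. We fix a relatively compact Borel set $D\subset M$ whose translates cover $M$ and overlap only in sets of measure zero. A \emph{$\Gamma$-line bundle} is a holomorphic line bundle to which the action lifts. It is given a smooth invariant metric $|\cdot|$.

\begin{definition}
For a $\Gamma$-line bundle $L$, let $H^0_{(1)}(M,L)$ be the space of holomorphic sections $F$ with $\|F\|_1:=\int_M|F|\,dV<\infty$. The \textbf{Poincar\'e map} is
\[
\Theta:H^0_{(1)}(M,L)\longrightarrow H^0(M,L)^\Gamma,\qquad \Theta F=\sum_{\gamma\in\Gamma}\gamma^*F .
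\]
\end{definition}

The series converges locally uniformly by the mean value inequality, and the space $H^0_{(1)}(M,L)$ does not depend on the invariant metrics. If invariant sections are normed by $\|s\|=\int_D|s|\,dV$, then $\|\Theta\|\le1$.

\begin{remark}\label{rmk known}
\begin{enumerate}
\item For the unit disc and $L=K_M^m$, the map $\Theta$ is onto for every $m\ge2$. This goes back to Poincar\'e \cite{Poi82}. Bers \cite{Bers65} proved it for arbitrary Fuchsian groups.
\item Earle \cite{Ear69} treated bounded homogeneous domains by means of reproducing formulas.
\item Koll\'ar \cite[Chapter 7]{Kol95} studied the problem for general coverings. He reduced it to $L^1$ and $L^\infty$ properties of the Bergman projection.
\item Lu--Zelditch \cite{LZ16} proved surjectivity for sufficiently high powers of a positive line bundle on a compact manifold. See also the kernel estimates of Ma--Marinescu \cite{MM15}. There the power is taken so large that the exponential decay of the Bergman kernel beats the volume growth of $M$.
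\end{enumerate}
\end{remark}

These results leave open whether Poincar\'e's theorem holds in higher dimensions with its original range of weights.

\begin{ques}[{cf.\ \cite[Chapter 7]{Kol95}}]\label{ques}
Let $X$ be a projective manifold whose canonical bundle is ample, or more generally big, and let $M\to X$ be a Galois covering. Is
$\Theta:H^0_{(1)}(M,K_M^m)\to H^0(X,K_X^m)$ surjective for every $m\ge2$?
\end{ques}

We show that the answer is yes. Our starting point is the work of Liu \cite{Liu25}, who proved that an $L^2$-estimate for $\dbar$ survives when the \emph{dual} metric is averaged over translations (see also \cite{LiuZhang26}). Liu uses this to smooth a singular metric. We average over $\Gamma$ instead, with coefficients read off from the right-hand side of the $\dbar$-equation. This changes the norm in which the equation can be solved.

It is convenient to work with dual metrics from the start. A \emph{weight} on a Hermitian line bundle $F$ is a function $W:M\to[0,\infty)$, not identically zero, such that $\log W$ is locally the sum of a plurisubharmonic function and a smooth function. It represents the dual of the singular metric $|\cdot|^2/W$. The curvature current of that metric is
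\[
c(F,W)=c(F)+i\ddbar\log W,
\]
where $c(F)$ is the curvature form of $|\cdot|$. A $\Gamma$-line bundle $N$ is \emph{nef} if for each $\varepsilon>0$ it has a smooth positive invariant weight with curvature at least $-\varepsilon\omega$. We consider the following hypothesis.

\begin{enumerate}
\item[(H)] $L=K_M\otimes B\otimes E$, where $B$ and $E$ are $\Gamma$-line bundles with invariant weights $g$ and $g_E$ such that
\[
c(B,g)\ge\delta\omega\ \text{ for some }\delta>0,\qquad c(E,g_E)\ge0,
\]
and $B\otimes K_M^{-1}$ is nef.
\end{enumerate}

\begin{theorem}\label{MT1}
Assume \textup{(H)}. There are a constant $C$ and an invariant weight $W_0\ge C^{-1}g\,g_E$ on $B\otimes E$ with the following property. For an $L$-valued form $f$ and $\gamma\in\Gamma$, put
\[
N_\gamma(f)=\Big(\int_{\gamma D}|f|^2\,W_0^{-1}\,dV\Big)^{1/2}.
\]
If $f$ is a $\dbar$-closed $L$-valued $(0,q)$-form with $q\ge1$ and $\sum_\gamma N_\gamma(f)<\infty$, then $\dbar u=f$ has a solution with
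\[
\sum_{\gamma\in\Gamma}N_\gamma(u)\le C\sum_{\gamma\in\Gamma}N_\gamma(f).
\]
\end{theorem}

The route to Question \ref{ques} has three steps.
\begin{itemize}
\item The bundle $B$ has a semi-positively curved weight which is better than integrable on $M$, however fast $\Gamma$ grows (Proposition \ref{prop mollifier}). This weight plays the role of the mollifier.
\item Convolving it with summable functions on $\Gamma$ gives enough weights to deduce Theorem \ref{MT1} from the $L^2$-estimate.
\item As in \cite{Liu25}, we use that forms of top degree are automatically $\dbar$-closed. Here this starts a descending induction on the degree, which ends with the surjectivity of $\Theta$ (Theorem \ref{thm general}).
\end{itemize}

\begin{theorem}\label{MT2}
Let $X$ be a projective manifold of general type and $M\to X$ a Galois covering. Then
\[
\Theta:H^0_{(1)}(M,K_M^m)\longrightarrow H^0(X,K_X^m)
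\]
is surjective for every $m\ge2$.
\end{theorem}

The same proof gives a numerical criterion for arbitrary line bundles, which makes Remark \ref{rmk known}-(4) effective. It also applies to bounded domains without any homogeneity assumption.

\begin{corollary}\label{cor other}
\begin{enumerate}
\item Let $L$ be a line bundle on a projective manifold $X$ such that $L\otimes K_X^{-1}$ is ample and $L\otimes K_X^{-2}$ is nef. Then for every Galois covering $M\to X$, the map $\Theta:H^0_{(1)}(M,L)\to H^0(X,L)$ is surjective.
\item Let $M\subset\CC^n$ be a bounded domain and $\Gamma\subset\operatorname{Aut}(M)$ a discrete subgroup with compact quotient. Then $\Theta:H^0_{(1)}(M,K_M^m)\to H^0(M,K_M^m)^\Gamma$ is surjective for every $m\ge2$.
\end{enumerate}
\end{corollary}

For quadratic differentials on Riemann surfaces, the next statement is a theorem of McMullen \cite{McM89}.

\begin{corollary}\label{cor amenable}
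In Theorem \ref{MT2}, suppose that $H^0(X,K_X^m)\ne0$. If the deck group is amenable, then $\Theta$ maps the open unit ball onto the open unit ball. Otherwise $\|\Theta\|<1$.
\end{corollary}

\begin{remark}
The hypotheses are sharp in the following sense. Note that no holomorphic function $F\not\equiv0$ on the unit ball has $|F|(1-|z|^2)^{-1}$ Lebesgue integrable, because the spherical means of $|F|$ increase.
\begin{enumerate}
\item Theorem \ref{MT2} fails for $m=1$. If $X$ is a curve of genus at least two and $M$ is the disc, then $H^0_{(1)}(M,K_M)=0$.
\item It fails without the assumption of general type. If $X$ is an abelian variety and $M=\CC^n$, then $H^0_{(1)}(M,K_M^m)=0$ for all $m$.
\item The exponent $2$ in Corollary \ref{cor other}-(1) cannot be replaced by a smaller number independent of $n$. Let $X$ be the quotient of the ball $M\subset\CC^n$, $n\ge2$, by a torsion-free cocompact lattice in $SU(n,1)$. Then $K_X=H^{n+1}$ with $H$ ample. For $L=H^{2n}$ we have $H^0_{(1)}(M,L)=0$, whereas $H^0(X,L)\neq0$ by Kodaira vanishing and Hirzebruch proportionality.
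\end{enumerate}
We do not treat non-compact quotients.
\end{remark}

Section \ref{ss pre} collects the $L^2$ tools and a finiteness lemma. Section \ref{ss conv} constructs the mollifier and proves Theorem \ref{MT1}. Section \ref{ss solution} proves Theorem \ref{MT2} and the two corollaries.

\section{Preliminaries}\label{ss pre}

We give $K_M$ the metric induced by $\omega$, and tensor products carry the product metrics. Let $d$ be the distance to a fixed point of $M$. Since $M/\Gamma$ is compact, $\omega$ is complete and has bounded curvature. By Bishop's volume comparison there is $\mu>0$ with
\begin{equation}\label{eq growth}
\int_Me^{-\mu d}\,dV<\infty .
\end{equation}
Every compact set meets only finitely many translates of $D$. The translates of a relatively compact set have bounded overlap. The operator $\dbar$ is taken in the sense of distributions.

\subsection{Weights and $L^2$-estimates}

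A weight is locally bounded and positive almost everywhere, and an invariant weight is bounded. We write
\[
\|f\|_W^2=\int_M|f|^2\,W^{-1}\,dV .
\]
This norm dominates the $L^2$ norm on each compact set.

Let $\calP(F)$ be the set of weights $W$ with $c(F,W)\ge0$. It contains $|h|^{2/k}$ for every nonzero holomorphic section $h$ of $F^k$. A sum of functions with plurisubharmonic logarithms again has a plurisubharmonic logarithm. Hence
\begin{equation}\label{eq cone}
\calP(F)\text{ is a cone, closed under locally uniformly convergent sums.}
\end{equation}
This classical fact is the rank one form of the convolution principle of \cite[Proposition 3.1]{BP08} and \cite{Liu25}, and it is the form we need.

\begin{lemma}[{\cite[Th\'eor\`eme 5.1]{Dem82}}]\label{lem Hor}
Let $W$ be a weight on a line bundle $F$ over the complete K\"ahler manifold $(M,\omega)$, with $c(F,W)\ge\varepsilon\omega$ for some $\varepsilon>0$. Let $f$ be a $\dbar$-closed $K_M\otimes F$-valued $(0,q)$-form with $q\ge1$ and $\|f\|_W<\infty$. Then there is $u$ with $\dbar u=f$ and $\|u\|_W^2\le\varepsilon^{-1}\|f\|_W^2$.
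\end{lemma}

\begin{lemma}[\cite{OT87}]\label{lem OT}
For a ball $V\subset\CC^n$ there is a constant $C$ with the following property. If $\varphi$ is plurisubharmonic on $V$ and $\varphi(x)>-\infty$, then some $h\in\calO(V)$ satisfies $h(x)=1$ and $\int_V|h|^2e^{-\varphi}\le Ce^{-\varphi(x)}$.
\end{lemma}

\subsection{Decay of the Bergman projection}

The next lemma is an estimate of Agmon type; compare \cite{Del98, BC00}. We include a proof because our weights are singular, and because we need the rate to be of order $\sqrt\varepsilon$.

\begin{lemma}\label{lem decay}
In the situation of Lemma \ref{lem Hor}, let $P$ be the orthogonal projection onto the holomorphic sections of $K_M\otimes F$, for the norm $\|\cdot\|_W$. Let $v$ be a compactly supported section with $\|v\|_W+\|\dbar v\|_W<\infty$. Then $\|e^{\kappa d}Pv\|_W<\infty$ for $\kappa=\sqrt\varepsilon/2$.
\end{lemma}

\begin{proof}
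We omit the subscript $W$ and put $Q=1-P$. Lemma \ref{lem Hor} gives
\begin{equation}\label{eq Q}
\|Qw\|\le\varepsilon^{-1/2}\|\dbar w\|
\end{equation}
whenever $\|w\|$ and $\|\dbar w\|$ are finite. Let $R>0$ and $\tau=\kappa\min(d,R)$. Then $\tau$ is bounded and Lipschitz, with $|\dbar\tau|\le\kappa$. Applying \eqref{eq Q} to $w=e^\tau Qv$, we get
\begin{equation}\label{eq Qw}
\|Qw\|\le\varepsilon^{-1/2}\|e^{\kappa d}\dbar v\|+\tfrac12\|w\|.
\end{equation}

On the Hilbert space of holomorphic sections, the operator $h\mapsto P(e^{-\tau}h)$ is self-adjoint and at least $e^{-\kappa R}$, so it is invertible. Choose $h$ such that $y=e^{-\tau}h$ satisfies $Py=Pw$. By \eqref{eq Q} we have $\|Qy\|\le\frac12\|y\|$, and therefore $\|Qy\|\le\|Pw\|/\sqrt3$. Moreover $\langle w,y\rangle=\langle Qv,h\rangle=0$. Thus
\[
\|Pw\|^2=-\langle Qw,Qy\rangle\le\|Qw\|\,\|Pw\|/\sqrt3 ,
\]
which gives $\frac{\sqrt3}2\|w\|\le\|Qw\|$. Together with \eqref{eq Qw}, this bounds $\|w\|$ independently of $R$. Letting $R\to\infty$ gives $\|e^{\kappa d}Qv\|<\infty$. Since $Pv=v-Qv$ and $v$ has compact support, the lemma follows.
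\end{proof}

\subsection{Finite generation with bounds}

For a set $S$ of holomorphic sections of a line bundle on $M$, let $\overline S$ be its closure under locally uniform convergence.

\begin{lemma}\label{lem finite}
Let $S$ be nonempty and let $U\Subset M$ be an open neighborhood of $\overline D$. There are $h_1,\dots,h_l\in S$ and a constant $C$ such that every $h\in\overline S$ satisfies
\[
|h(x)|\le C\,\sup_U|h|\cdot\max_i|h_i(x)|\qquad(x\in D).
\]
\end{lemma}

\begin{proof}
We use standard facts on coherent sheaves \cite{GR84}. By the Noether property, the subsheaf $\calA$ generated by $S$ is coherent, and finitely many $h_i\in S$ generate it over $U$. The sections of $\calA$ over any open set are closed under locally uniform convergence. In particular $\overline S\subset\calA(M)$.

Let $V\subset U$ be a coordinate ball. By Cartan's Theorem B, the map $\calO(V)^l\to\calA(V)$, $(a_i)\mapsto\sum a_ih_i$, is a surjection of Fr\'echet spaces, so it is open. Hence for $V'\Subset V$, each $h\in\overline S$ can be written as $\sum a_ih_i$ with $\sup_{V'}|a_i|\le C\sup_U|h|$. Finitely many such $V'$ cover $\overline D$.
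\end{proof}

\section{From $L^2$-estimates to $\ell^1$-estimates by convolution}\label{ss conv}

In this section we assume (H). After multiplying $\omega$ and $g$ by constants, we may suppose that $c(B,g)\ge\omega$ and $g\le1$. Our first goal is the following.

\begin{proposition}\label{prop mollifier}
There are $a\in(0,1)$, a continuous weight $\rho\in\calP(B)$ and numbers $\lambda_\gamma>0$ with $\sum_{\gamma}\lambda_\gamma^a<\infty$ such that, on $D$,
\[
g\le\rho\qquad\text{and}\qquad\rho\circ\gamma\le\lambda_\gamma\,\rho\quad(\gamma\in\Gamma).
\]
\end{proposition}

We build $\rho$ from sections of a fixed power of $B$. The first lemma is the standard construction of Demailly \cite{Dem92}.

\begin{lemma}\label{lem supply}
There are an integer $k\ge2$ and a constant $C$ such that, for each $x\in D$ with $g(x)>0$, some $h\in H^0(M,B^k)$ satisfies
\[
|h(x)|^2=g(x)^{k-1},\qquad\int_M|h|^2g^{1-k}\,dV\le C.
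\]
\end{lemma}

\begin{proof}
Cover $\overline D$ by finitely many coordinate balls $V'\Subset V$, with $B$ trivial near $\overline V$. For each pair choose $\eta\in C_c^\infty(V)$ with $0\le\eta\le1$ and $\eta=1$ near $\overline{V'}$. For $x\in V'$ put $\psi_x=n\eta\log|z-z(x)|^2$, extended by zero. Uniformly in $x$, the function $\psi_x$ is bounded above, is bounded on $\supp\dbar\eta$, and satisfies $i\ddbar\psi_x\ge-C\omega$. So we can fix $k\ge2$ such that all the weights $W_x=g^{k-1}e^{\psi_x}$ satisfy $c(B^k\otimes K_M^{-1},W_x)\ge\omega$.

By Lemma \ref{lem OT}, there is a holomorphic section $h_0$ of $B^k$ over $V$ with $|h_0(x)|^2=g(x)^{k-1}$ and $\int_V|h_0|^2g^{1-k}dV\le C$. By Lemma \ref{lem Hor}, we can solve $\dbar u=h_0\dbar\eta$ with $\|u\|_{W_x}\le C$. The section $u$ is holomorphic near $x$. It vanishes at $x$ because $W_x^{-1}\ge|z-z(x)|^{-2n}$ there. Take $h=\eta h_0-u$.
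\end{proof}

Fix this $k$. Put $d\nu=g\,dV$, and write $[h]=|h|\,g^{-k/2}$ for a section $h$ of $B^k$. For $r>0$ define
\[
A^r=\Big\{h\in H^0(M,B^k):\ \int_M[h]^r\,d\nu<\infty\Big\}.
\]
The sections in Lemma \ref{lem supply} lie in $A^2$. We now lower the exponent. The device of putting a power of the section itself into the weight is taken from Berndtsson--P\u{a}un \cite[Proposition 0.2]{BP10}.

\begin{lemma}\label{lem step}
Let $2/k<r\le2$ and
\[
\frac1r\le\frac1{r'}\le\frac1r+\frac{\sqrt{kr-2}}{4\mu}.
\]
Then $A^r\subset\overline{A^{r'}}$.
\end{lemma}

\begin{proof}
Let $0\neq h\in A^r$ and $\varepsilon=kr/2-1>0$. Since $N=B\otimes K_M^{-1}$ is nef, there is a smooth invariant function $\eta$ with $c(N,e^\eta)\ge-\frac\varepsilon2\omega$. Consider the weight
\[
W=e^\eta\,g^\varepsilon\,|h|^{2-r}
\]
on $B^k\otimes K_M^{-1}=N\otimes B^{k-1}$. As $2-r=\frac2k(k-1-\varepsilon)\ge0$, its curvature is
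\[
c(N,e^\eta)+\varepsilon\,c(B,g)+(k-1-\varepsilon)\,c(B,|h|^{2/k})\ge\tfrac\varepsilon2\,\omega .
\]
For a section $v$ of $B^k$ we have
\[
\|v\|_W^2=\int_M[v]^2\,[h]^{r-2}\,e^{-\eta}\,d\nu .
\]
Since $\eta$ is bounded, it follows that $\|h\|_W<\infty$.

Choose $\chi_j\in C_c^\infty(M)$ with $0\le\chi_j\le1$ and $\chi_j\to1$ pointwise. Put $h_j=P(\chi_jh)$, where $P$ is the projection for the weight $W$. Then $h_j\to h$ in the norm $\|\cdot\|_W$, hence locally uniformly. Lemma \ref{lem decay}, applied with $\varepsilon/2$, gives $\|e^{\kappa d}h_j\|_W<\infty$ for $\kappa=\frac14\sqrt{kr-2}$. Now write
\[
[h_j]=\big([h_j]\,[h]^{\frac r2-1}e^{\kappa d}\big)\cdot[h]^{1-\frac r2}\cdot e^{-\kappa d}.
\]
The first factor is in $L^2(\nu)$. The second is in $L^{p_1}(\nu)$ with $1/p_1=1/r-1/2$. By \eqref{eq growth} and $g\le1$, the third is in $L^{p_2}(\nu)$ whenever $0\le1/p_2\le\kappa/\mu$. Take $1/p_2=1/r'-1/r$. H\"older's inequality for products, which holds for all positive exponents, gives $h_j\in A^{r'}$.
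\end{proof}

The curvature available in this argument tends to zero as $r$ decreases to $2/k$. However, the gain is of the order of its square root, and this lets us pass the critical exponent.

\begin{lemma}\label{lem cross}
There is $r\in(0,2/k)$ with $A^2\subset\overline{A^r}$.
\end{lemma}

\begin{proof}
Let $T$ be the set of $t\ge1/2$ with $A^2\subset\overline{A^{1/t}}$. It contains $1/2$. By Lemma \ref{lem step}, if $t\in T$ and $t<k/2$, then
\[
[t,t+\phi(t)]\subset T,\qquad\text{where }\ \phi(t)=\frac1{4\mu}\sqrt{\frac{k-2t}{t}}.
\]
Since $\phi$ is continuous and positive on $[1/2,k/2)$, this whole interval lies in $T$. For $t<k/2$ close to $k/2$ we have $\phi(t)>k/2-t$. Hence $T$ contains a number larger than $k/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop mollifier}]
Take $r$ from Lemma \ref{lem cross} and put $a=kr/2\in(0,1)$. Choose open sets $\overline D\subset U\Subset U'\Subset M$. We claim that every $h\in H^0(M,B^k)$ satisfies
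\begin{equation}\label{eq sup}
\sup_U|h|^r\le C\int_{U'}|h|^rg^{1-a}\,dV=C\int_{U'}[h]^r\,d\nu .
\end{equation}
For $x\in U$, let $\operatorname{av}$ denote the average over a small coordinate ball of fixed radius centered at $x$. The sub-mean value inequality, the local integrability of $\log g$ and Jensen's inequality give, in turn,
\[
\log|h(x)|^r\le C+\operatorname{av}\log|h|^r
\le C'+\operatorname{av}\log\big(|h|^rg^{1-a}\big)
\le C'+\log\operatorname{av}\big(|h|^rg^{1-a}\big).
\]
This proves \eqref{eq sup}. Applying it to the translates of $h$ and summing, we obtain
\begin{equation}\label{eq summable}
\sum_{\gamma\in\Gamma}\ \sup_{\gamma U}|h|^r<\infty\qquad(h\in A^r).
\end{equation}

Apply Lemma \ref{lem finite} to $S=A^r$. Since $A^2\ne0$, we have $A^r\ne0$, and we may take the resulting sections $h_1,\dots,h_l$ to be nonzero. Put
\[
\rho=\sum_{i=1}^l|h_i|^{2/k}.
\]
By \eqref{eq cone}, $\rho\in\calP(B)$. Each $\gamma^*h_i$ lies in $A^r$. So Lemma \ref{lem finite} gives $\rho\circ\gamma\le\lambda_\gamma\rho$ on $D$, with
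\[
\lambda_\gamma=C\max_i\sup_{\gamma U}|h_i|^{2/k}.
\]
Since $2a/k=r$, \eqref{eq summable} shows that $\sum_\gamma\lambda_\gamma^a<\infty$.

Finally, let $x\in D$ with $g(x)>0$, and let $h$ be the section from Lemma \ref{lem supply}. It lies in $A^2\subset\overline{A^r}$. Since $g\le1$, its unweighted $L^2$ norm is bounded independently of $x$, and hence so is $\sup_U|h|$. Lemma \ref{lem finite} yields
\[
g(x)^k\le g(x)^{k-1}=|h(x)|^2\le C\rho(x)^k .
\]
Multiplying $\rho$ by a constant gives $g\le\rho$ on $D$.
\end{proof}

As $a<1$, the sum $\Lambda=\sum_\gamma\lambda_\gamma$ is finite. For a bounded function $t:\Gamma\to[0,\infty)$, not identically zero, define the convolutions
\[
t*\rho=\sum_{\beta\in\Gamma}t_\beta\;\rho\circ\beta^{-1},\qquad
(t*\lambda)_\gamma=\sum_{\beta\in\Gamma}t_\beta\,\lambda_{\beta^{-1}\gamma}.
\]
Let $\bar\rho=\sum_\beta\rho\circ\beta^{-1}$ be the convolution of $\rho$ with the constant function $1$. It is invariant.

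\begin{lemma}\label{lem conv}
We have $t*\rho\in\calP(B)$, and
\[
\Lambda^{-1}\,t_\gamma\,\bar\rho\ \le\ t*\rho\ \le\ (t*\lambda)_\gamma\,\bar\rho\qquad\text{on }\gamma D .
\]
Moreover $g\le\bar\rho$ on $M$.
\end{lemma}

\begin{proof}
On $\gamma D$, Proposition \ref{prop mollifier} gives $\rho\circ\beta^{-1}\le\lambda_{\beta^{-1}\gamma}\,\rho\circ\gamma^{-1}$. So the series converges locally uniformly, and $t*\rho\in\calP(B)$ by \eqref{eq cone}. The same inequality shows that, on $\gamma D$,
\[
t_\gamma\,\rho\circ\gamma^{-1}\le t*\rho\le(t*\lambda)_\gamma\,\rho\circ\gamma^{-1},
\qquad
\rho\circ\gamma^{-1}\le\bar\rho\le\Lambda\,\rho\circ\gamma^{-1}.
\]
This proves the two bounds. The inequality $g\le\bar\rho$ holds on $D$, and therefore everywhere by invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Put
\[
W_0=g^{1-a}\,\bar\rho^{\,a}\,g_E .
\]
This is an invariant weight, and $W_0\ge g\,g_E$. Let $f\ne0$ be as in the theorem. Write $c_\gamma=N_\gamma(f)$, and normalize so that $\sum_\gamma c_\gamma=1$. Take $t_\gamma=c_\gamma^{1/a}$ and
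\[
W=g^{1-a}\,(t*\rho)^a\,g_E .
\]
By Lemma \ref{lem conv}, $c(B\otimes E,W)\ge(1-a)\omega$. The same lemma and the subadditivity of $x\mapsto x^a$ give
\begin{equation}\label{eq compare}
\Lambda^{-a}c_\gamma\,W_0\le W\le c'_\gamma\,W_0\quad\text{on }\gamma D,
\qquad c'_\gamma:=\sum_\beta c_\beta\,\lambda_{\beta^{-1}\gamma}^a>0 .
\end{equation}
Note that $\sum_\gamma c'_\gamma=\sum_\gamma\lambda_\gamma^a$.

By the lower bound in \eqref{eq compare},
\[
\|f\|_W^2\le\Lambda^a\sum_{c_\gamma>0}\frac{N_\gamma(f)^2}{c_\gamma}=\Lambda^a .
\]
Lemma \ref{lem Hor} provides $u$ with $\dbar u=f$ and $\|u\|_W^2\le\Lambda^a/(1-a)$. By the Cauchy--Schwarz inequality and the upper bound in \eqref{eq compare},
\[
\Big(\sum_\gamma N_\gamma(u)\Big)^2
\le\sum_\gamma c'_\gamma\cdot\sum_\gamma\frac{N_\gamma(u)^2}{c'_\gamma}
\le\sum_\gamma c'_\gamma\cdot\|u\|_W^2
\le\frac{\Lambda^a}{1-a}\sum_\gamma\lambda_\gamma^a .
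\]
The right-hand side does not depend on $f$.
\end{proof}

\begin{remark}
Changing the exponent by choosing a weight adapted to the data is the principle behind Rubio de Francia's extrapolation theorem \cite{RdF84}. The strict inequality $a<1$ leaves room for the strictly positively curved factor $g^{1-a}$. This is what allows the weight $m=2$ in Theorem \ref{MT2}.
\end{remark}

\section{Solution to Question \ref{ques}}\label{ss solution}

Choose $\chi\in C_c^\infty(M)$ with $\chi\ge0$ such that the translates $\chi_\gamma=\chi\circ\gamma^{-1}$ sum to $1$. An invariant section $s$ is then the Poincar\'e series of the smooth section $\chi s$. Correcting $\chi s$ by Theorem \ref{MT1} makes it holomorphic, but may change its Poincar\'e series. To prevent this we use the bar complex of $\ell^1$-homology (compare \cite{Gro82}), together with Theorem \ref{MT1} in every degree.

Assume (H), and let $W_0$ and $N_\gamma$ be as in Theorem \ref{MT1}. Let $e$ be the identity of $\Gamma$, and write $\gamma\cdot f=(\gamma^{-1})^*f$. For $j\ge-1$ and $q\ge0$, let $C_j^q$ be the space of families $f=(f_{\gamma_0,\dots,\gamma_j})$ of $L$-valued $(0,q)$-forms on $M$, indexed by $\Gamma^{j+1}$, such that
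\[
f_{\gamma\gamma_0,\dots,\gamma\gamma_j}=\gamma\cdot f_{\gamma_0,\dots,\gamma_j}\qquad(\gamma\in\Gamma)
\]
and
\[
\sum_{\gamma_0,\dots,\gamma_j}\Big(N_e(f_{\gamma_0,\dots,\gamma_j})+N_e(\dbar f_{\gamma_0,\dots,\gamma_j})\Big)<\infty .
\]
Here each component and its $\dbar$ are required to be locally square integrable. An element of $C_{-1}^q$ is a single invariant form. The operator $\dbar:C_j^q\to C_j^{q+1}$ acts on components.

\begin{lemma}\label{lem exact}
If $j\ge0$ and $q\ge1$, then every $\dbar$-closed element of $C_j^q$ lies in $\dbar C_j^{q-1}$.
\end{lemma}

\begin{proof}
Since $\Gamma$ acts freely on $\Gamma^{j+1}$, an equivariant family is determined by the components $f_{e,\gamma_1,\dots,\gamma_j}$, and these can be prescribed arbitrarily. By the invariance of $W_0$,
\begin{equation}\label{eq unfold}
\sum_{\gamma_0,\dots,\gamma_j}N_e(f_{\gamma_0,\dots,\gamma_j})
=\sum_{\gamma_1,\dots,\gamma_j}\ \sum_\gamma N_\gamma(f_{e,\gamma_1,\dots,\gamma_j}).
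\end{equation}
Apply Theorem \ref{MT1} to each $f_{e,\gamma_1,\dots,\gamma_j}$, and extend the solutions by equivariance. By \eqref{eq unfold}, the resulting family lies in $C_j^{q-1}$.
\end{proof}

Define $b:C_j^q\to C_{j-1}^q$ for $j\ge0$, and $\sigma:C_j^q\to C_{j+1}^q$ for $j\ge-1$, by
\begin{align*}
(bf)_{\gamma_0,\dots,\gamma_{j-1}}&=\sum_{i=0}^j(-1)^i\sum_{\gamma\in\Gamma}f_{\gamma_0,\dots,\gamma_{i-1},\gamma,\gamma_i,\dots,\gamma_{j-1}},\\
(\sigma f)_{\gamma_0,\dots,\gamma_{j+1}}&=\chi_{\gamma_0}\,f_{\gamma_1,\dots,\gamma_{j+1}} .
\end{align*}
We set $b=0$ on $C_{-1}^q$. The series defining $bf$ and $b\dbar f$ converge absolutely in weighted $L^2$ on each translate of $D$, and hence in $L^2_{\mathrm{loc}}$. So $b$ is well defined and commutes with $\dbar$. The map $\sigma$ is well defined because only finitely many $\chi_\gamma$ are nonzero near $\overline D$.

We have
\begin{equation}\label{eq homotopy}
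b^2=0,\qquad b\sigma+\sigma b=\mathrm{id}.
\end{equation}
The first identity is the usual cancellation in the bar complex. For the second, the term $i=0$ in $b\sigma f$ equals $f$ because $\sum\chi_\gamma=1$, and the other terms add up to $-\sigma bf$.

\begin{theorem}\label{thm general}
Assume \textup{(H)}. If $s\in H^0(M,L)^\Gamma$ satisfies $\int_D|s|^2(g\,g_E)^{-1}dV<\infty$, then $s=\Theta F$ for some $F\in H^0_{(1)}(M,L)$.
\end{theorem}

\begin{proof}
We prove the following statement for $j=n,n-1,\dots,0$.
\begin{enumerate}
\item[$(S_j)$] If $f\in C_{j-1}^j$ satisfies $\dbar f=0$ and $bf=0$, then $f=bG$ for some $G\in C_j^j$ with $\dbar G=0$.
\end{enumerate}

For $j=n$ take $G=\sigma f$. It satisfies $bG=f$ by \eqref{eq homotopy}, and it is $\dbar$-closed because it has top degree.

Let $0\le j<n$, assume $(S_{j+1})$, and let $f$ be as in $(S_j)$. The element $f'=\dbar\sigma f\in C_j^{j+1}$ is $\dbar$-closed, and
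\[
bf'=\dbar\,b\sigma f=\dbar f=0 .
\]
By $(S_{j+1})$, we have $f'=bG'$ for some $\dbar$-closed $G'\in C_{j+1}^{j+1}$. By Lemma \ref{lem exact}, $G'=\dbar u$ for some $u\in C_{j+1}^j$. Put $G=\sigma f-bu$. Then $\dbar G=f'-bG'=0$ and $bG=b\sigma f=f$. This proves $(S_j)$.

Since $W_0\ge C^{-1}g\,g_E$, the section $s$ lies in $C_{-1}^0$. By $(S_0)$, $s=bG$ for some $\dbar$-closed $G\in C_0^0$. The section $F=G_e$ is holomorphic, and
\[
s=\sum_\gamma G_\gamma=\sum_\gamma\gamma\cdot F .
\]
Since $W_0$ is bounded and $D$ has finite volume, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq L1}
\|v\|_1\le C\sum_\gamma N_\gamma(v)
\end{equation}
for every measurable section $v$. By \eqref{eq unfold} and \eqref{eq L1}, $F$ is integrable. Hence $\Theta F=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Let $\omega$ be the lift of a K\"ahler form on $X$. By Kodaira's lemma, a multiple of $K_X$ is the sum of an ample divisor and an effective divisor. So $K_M$ has an invariant weight $g_0$ with $c(K_M,g_0)\ge\delta_0\omega$ for some $\delta_0>0$. By Skoda's integrability theorem \cite{Sko72}, $e^{-\theta\varphi}$ is integrable on a given compact set for every quasi-plurisubharmonic $\varphi$ and all small $\theta>0$. So we can fix $\theta\in(0,1)$ with $\int_Dg_0^{-\theta}\,dV<\infty$.

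Let $s\ne0$ be the lift of an $m$-canonical form on $X$. Put
\[
B=K_M,\quad g=g_0^{\theta}\,|s|^{2(1-\theta)/m},\qquad
E=K_M^{m-2},\quad g_E=|s|^{2(m-2)/m}.
\]
Then $c(B,g)\ge\theta\delta_0\omega$ and $c(E,g_E)\ge0$, and $B\otimes K_M^{-1}$ is trivial. Thus (H) holds with $L=K_M^m$. The function
\[
|s|^2(g\,g_E)^{-1}=|s|^{2(1+\theta)/m}\,g_0^{-\theta}
\]
is integrable on $D$. By Theorem \ref{thm general}, $s$ lies in the image of $\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor other}]
For (1), let $B$ be the lift of $L\otimes K_X^{-1}$, with the lift of a smooth weight of positive curvature, and let $E$ be trivial.

For (2), recall that a discrete group of automorphisms of a bounded domain acts properly discontinuously. Let $\omega$ be the Bergman metric, and define $g$ by requiring $g\,dV$ to be the Bergman kernel form on the diagonal. Take $B=K_M$, $E=K_M^{m-2}$ and $g_E=g^{m-2}$.

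In both cases (H) holds with smooth positive weights. So Theorem \ref{thm general} applies to every invariant holomorphic section.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor amenable}]
Since $H^0(X,K_X^m)$ has finite dimension, Theorem \ref{MT2} gives a bounded linear right inverse $R$ of $\Theta$. The map $\Theta$ extends, with norm at most $1$, to all integrable measurable sections.

Suppose that $\Gamma$ is amenable, and let $0<\|s\|<1$. Choose finite F{\o}lner sets $S_j\subset\Gamma$, so that $|S_j\beta\setminus S_j|=o(|S_j|)$ for each $\beta\in\Gamma$. Put
\[
\xi_j=|S_j|^{-1}\sum_{\gamma\in S_j}\chi_\gamma .
\]
Then $\Theta(\xi_js)=s$ and $\|\xi_js\|_1=\|s\|$.

Let $T$ be the finite set of those $\gamma$ for which $\supp\chi_\gamma$ meets $\overline D$. We have $|\dbar\xi_j|\le C/|S_j|$ everywhere. Moreover $\dbar\xi_j=0$ on $\beta D$ unless $\beta T$ meets both $S_j$ and its complement, and there are only $o(|S_j|)$ such elements $\beta$. Using the data (H) attached to $s$ in the proof of Theorem \ref{MT2}, we conclude that
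\[
\sum_\beta N_\beta(s\,\dbar\xi_j)\to0 .
\]
By Theorem \ref{MT1} and \eqref{eq L1}, there are $u_j$ with $\dbar u_j=s\,\dbar\xi_j$ and $\|u_j\|_1\to0$. The holomorphic sections $F_j=\xi_js-u_j$ satisfy $\|F_j\|_1\to\|s\|$ and $\Theta F_j\to s$. For large $j$, the section $F_j+R(s-\Theta F_j)$ has norm less than $1$ and is mapped to $s$.

\medskip

For the second assertion we follow McMullen's argument. Suppose that $\|\Theta\|=1$. Then there are $F_j$ with $\|F_j\|_1=1$ and $\Theta F_j\to s$, where $\|s\|=1$. The functions $f_j=F_j/s$ are holomorphic on the connected invariant open set $M'=\{s\ne0\}$. They satisfy
\[
\int_M|f_j|\,|s|\,dV=1,\qquad
\int_M(\re f_j)\,|s|\,dV=\int_D\re\Big(\frac{\Theta F_j}s\Big)|s|\,dV\to1 .
\]
Since $|\im f_j|^2=(|f_j|-\re f_j)(|f_j|+\re f_j)$, the Cauchy--Schwarz inequality gives $\int_M|\im f_j|\,|s|\,dV\to0$.

Fix $x\in M'$ and put $p_j(\gamma)=f_j(\gamma x)$. Then $p_j\in\ell^1(\Gamma)$ and
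\[
\sum_\gamma p_j(\gamma)=\frac{\Theta F_j(x)}{s(x)}\to1 .
\]
Given $\beta\in\Gamma$, let $U\Subset M'$ be a neighborhood of a path from $x$ to $\beta x$. Interior gradient estimates for the harmonic function $\im f$ give
\[
|f(\beta x)-f(x)|\le C_\beta\int_U|\im f|\,|s|\,dV\qquad(f\in\calO(M')).
\]
Applying this to $f_j\circ\gamma$ and summing over $\gamma$, we obtain $\sum_\gamma|p_j(\gamma\beta)-p_j(\gamma)|\to0$. Thus the probability measures $|p_j|/\|p_j\|_{\ell^1}$ are asymptotically invariant under right translations. By Reiter's criterion, $\Gamma$ is amenable.
\end{proof}

\end{document}
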